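\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\lan}{\langle}
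\newcommand{\ran}{\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[2]{\smallskip\noindent{\sc Step #1}: {\em #2}}

\begin{document}

\title[Gromov convergence of the heat flow]{Gromov convergence of the heat flow on gauged holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gradient flow of the vortex functional on gauged holomorphic maps from a closed Riemann surface to a polarized projective manifold, acted on by any compact connected Lie group. We prove that every flow line has a Gromov limit modulo gauge as $t\to\infty$, with no passage to a subsequence. In particular, the bubble tree is unique. Over each bubble point it is a chain of closures of $\C^*$-orbits, and each sphere forms at a scale $e^{a_0t}t^{a_1}(\log t)^{a_2}(\log\log t)^{a_3}\cdots$. The proof is by an asymptotic formula for the flow in terms of iterated logarithms, whose error tends to zero. No stability or genericity assumption is made.
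\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Gauged holomorphic maps are the equivariant counterparts of holomorphic curves. Each consists of a connection together with a holomorphic section of an associated K\"ahler fibration. The norm square of the moment map for the gauge group is the {\em vortex functional}. Venugopalan \cite{V} proved that its downward gradient flow, the {\em heat flow}, exists for all time. She also proved that, along some sequence of times and modulo gauge, a flow line converges to a critical point with trees of spheres attached in finitely many fibers. Her theorem leaves open whether the limit depends on the sequence. The question is most delicate for the spheres. A very small bubble has almost no influence on the functional, so decay of the functional does not keep it from oscillating. In this paper we show that, for projective targets, the entire limit is independent of the sequence, and we determine the form of the bubbles and of their scales.

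The model for such results is Kirwan's study \cite{Kirwan} of the norm square of a moment map, and its gauge theoretic version due to Atiyah and Bott \cite{AB}. R{\aa}de \cite{Rade} proved convergence of the Yang-Mills flow on a surface. For gauged holomorphic maps, Trautwein \cite{Tr} proved convergence of the whole flow line when the target is real analytic, equivariantly convex and free of holomorphic spheres. As he observes, the last condition excludes every compact target with a non-trivial action. Lin \cite{Lin} proved long time existence over K\"ahler manifolds, and Song and Wang \cite{SW} studied bubbling of the full Yang-Mills-Higgs flow along sequences of times. In another direction, Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP1,HKKP2} discovered that the flows for quiver representations and for bundles on curves are governed by iterated logarithms. Lam \cite{Lam} has extended this, up to a bounded error, to finite dimensional moment map flows, as conjectured by Ib\'a\~nez N\'u\~nez \cite{IN}, and to semistable bundles with locally free graded object. No bubbles form in those settings.

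We now give the set-up and the results. Let $\Sigma$ be a closed connected Riemann surface with a smooth metric, $K$ a compact connected Lie group with complexification $G$, and $P\to\Sigma$ a principal $K$-bundle. Let $V$ be a unitary representation of $K$ and $X\subset\PP(V)$ a connected $K$-invariant closed complex submanifold. We equip $X$ with a positive multiple of the Fubini-Study form and with any moment map $\Phi$. The vortex functional of a gauged holomorphic map $(A,u)$ is $\|{*F_A}+\Phi(u)\|_{L^2}^2$, and all flow lines have smooth initial data. Put
\[
\ell_0(t)=t,\qquad \ell_{k+1}(t)=\log\ell_k(t).
\]
A {\em scale} is a function $\exp(\sum_k a_k\ell_k(t))$, the sum being finite, that tends to zero as $t\to\infty$.

\begin{theorem}\label{thm:gromov}{\rm(Gromov convergence of the flow)}
Let $(A_t,u_t)$ be a heat flow line. There are unitary gauge transformations $k_t$, a smooth critical point $(A_\infty,u_\infty)$ and a finite set $Z\subset\Sigma$ such that the following hold as $t\to\infty$.
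\begin{enumerate}
\item $k_tA_t\to A_\infty$ in $W^{1,p}$ for all $p<\infty$, and $k_tu_t\to u_\infty$ in $C^1_{\rm loc}(\Sigma\setminus Z)$.
\item Let $z$ be a coordinate centered at $z_0\in Z$. There are scales $\rho_1\gg\dots\gg\rho_r$ and non-constant holomorphic spheres $\sigma_1,\dots,\sigma_r$ in the fiber $P(X)_{z_0}$ such that
\[
(k_tu_t)(\rho_l(t)z)\to\sigma_l(z)
\]
in $C^1_{\rm loc}(\C\setminus\{0\})$, and in $C^1_{\rm loc}(\C)$ if $l=r$. The image of each $\sigma_l$ is the closure of an orbit of a one-parameter subgroup $\C^*\to G$.
\item The spheres form a chain: $\sigma_1(\infty)=u_\infty(z_0)$ and $\sigma_{l+1}(\infty)=\sigma_l(0)$. The images of the necks shrink to these nodes, and $\deg u_0$ is the sum of $\deg u_\infty$ and the degrees of all the spheres.
\end{enumerate}
Thus $k_t(A_t,u_t)$ Gromov converges to one stable gauged map. For flow lines in the same complex gauge orbit, the critical point, the set $Z$ and the scales can be taken to be the same, and the spheres then differ by a complex automorphism of $(A_\infty,u_\infty)$.
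\end{theorem}

We deduce this from a formula for the flow itself.

\begin{theorem}\label{thm:asymp}{\rm(Asymptotics of the flow)}
For every complex gauge orbit of gauged holomorphic maps there are a point $(A_*,u_*)$ of the orbit, a smooth critical point $(A_\infty,u_\infty)$, and commuting Hermitian infinitesimal automorphisms $\xi_0,\dots,\xi_n$ of $(A_\infty,u_\infty)$, with the following property. Every flow line in the orbit satisfies
\[
k_t(A_t,u_t)=h_t\,b\,\exp\big(t\xi_0+\ell_1(t)\xi_1+\dots+\ell_n(t)\xi_n\big)(A_*,u_*).
\]
Here $k_t$ is unitary, $b$ is a complex automorphism of $(A_\infty,u_\infty)$ independent of $t$, and $h_t\to\Id$ in $W^{2,p}$ for all $p<\infty$.
\end{theorem}

The logarithms do occur in the scales. Remark \ref{rem:example} exhibits bubbles of size $(t\log t)^{-1/2}$ for a circle acting on $\PP^1$. We point out two limitations. The subsequential theorem in \cite{V} holds for all compact K\"ahler targets, whereas we treat polarized projective ones. Also, as in \cite{V}, our convergence is modulo unitary gauge transformations, and we do not prove that $k_t$ can be taken constant.

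The proof has two parts. We first record the bubbles by the zeros of a section, as in the Quot scheme compactification of gauged maps \cite{GSW}, and reduce the flow to a finite dimensional one. Here we use Donaldson's comparison principle \cite{Do} and a slice at the limit, an idea also used in \cite{CS,Lam}. The point of difference is that the bubbles survive in the reduced potential, which is not smooth at the limit and has logarithmic terms. The known finite dimensional theorems therefore do not apply. The second part analyzes this potential one time scale after another. The scheme of passing to ever smaller stabilizers comes from \cite{HKKP1,IN,Lam}, and the algebraic ingredients are those of Kempf \cite{Kempf}, King \cite{King} and Luna \cite{Luna}. We replace explicit expansions by estimates up to constants, and recover convergence from o-minimality and an argument of Opial's type \cite{Opial}.

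Section \ref{sec:prelim} sets up pairs, the comparison principle and slices. Section \ref{sec:red} carries out the reduction, and Section \ref{sec:conv} proves Theorems \ref{thm:gromov} and \ref{thm:asymp}. The result on the finite dimensional flow that is used there is proved in Section \ref{sec:model}. The appendix lists the facts we need about o-minimal structures.

\section{Preliminaries}\label{sec:prelim}

\subsection{Pairs}
We view $K$ as a group of unitary matrices and call the elements of $\fp=i\fk$ {\em Hermitian}. The invariant inner product of $\fk$ extends to a Hermitian one on $\fg$, and $\Herm:\fg\to\fp$ is the projection. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. The letter $\eps$ denotes a small positive constant that may change from line to line. Flow lines and their limits stay in $P(X)$, so we may take $X=\PP(V)$.

Let $E=P\times_KV$. A gauged holomorphic map $(A,u)$ is a holomorphic line subbundle $\cL^{-1}\subset E$, and $\deg u:=\deg\cL$. Fix $\cL$, with a metric. A {\em pair} $x=(A,\phi)$ is a connection with a non-zero holomorphic section $\phi$ of $E\otimes\cL$, taken up to a scalar. We allow $\phi$ to have zeros. The map $[\phi]$ extends across them, so a pair has an underlying gauged holomorphic map. Pairs are given the $W^{1,2}\times W^{2,2}$ topology.

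Let $\mu(x)=\pm i(*F_A+\Phi[\phi])$, a Hermitian section. The pointwise pairing of its second term with $\eta$ is $\kappa\lan\eta\phi,\phi\ran/|\phi|^2+\lan\tau,\eta\ran$, with $\kappa>0$ and $\tau$ central. By dominated convergence, $\mu$ is a continuous map to $L^2$. Let $I_x\eta=(-\delbar_A\eta,\eta_{[\phi]})$ be the infinitesimal action of $\eta\in\Gamma(P(\fg))$. Put $H_x(\eta,\eta')=\lan I_x\eta,I_x\eta'\ran_{L^2}$ and $H_x(\eta)=H_x(\eta,\eta)$. We fix the sign of $\mu$ and normalize the metric so that the moment map identity reads
\begin{equation}\label{eq:moment}
\tfrac{d}{ds}\big|_{s=0}\lan\mu(e^{s\eta}x),\eta'\ran=\re H_x(\eta,\eta')\qquad\text{for Hermitian }\eta'.
\end{equation}
For anti-Hermitian $\eta$ the left side is $\lan[\eta,\mu(x)],\eta'\ran$. So if $\mu(x)$ is central, then Hermitian and anti-Hermitian sections are $\re H_x$-orthogonal, and $H_x(\eta)=H_x(\eta^*)$. On Hermitian sections, $H_x$ is the quadratic form of an operator $\Delta_x$, which is $d_A^*d_A$ plus a bounded non-negative term of order zero. Since $I_{gx}(g\eta g^{-1})=g_*I_x\eta$, we have
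\begin{equation}\label{eq:qsc}
H_{gx}(g\eta g^{-1})\asymp H_x(\eta).
\end{equation}
The constants depend only on $\sup|g^{\pm1}|$, and are $1+O(\sup|g-\Id|)$ for $g$ near $\Id$.

\subsection{The heat flow}
Flow lines are the curves $g(t)x$ with $g'g^{-1}=-\mu(gx)$. They exist for all time by \cite[Theorem 1.1]{V} and \cite{Lin}, applied to the underlying gauged map. Along a flow line $(\partial_t+\Delta_x)\mu=0$. Hence $|\mu|$ is a subsolution of the heat equation. Also, $\cE:=\|\mu\|^2_{L^2}$ decreases at the rate $2H_x(\mu)$, and $H_x(\mu)$ is the square of the $L^2$ speed of $(A,[\phi])$.

The {\em error} of a curve $\gamma(t)$ of complex gauge transformations is
\[
e=\Herm(\gamma'\gamma^{-1})+\mu(\gamma x).
\]
If $\gamma_2=ke^\eta\gamma_1$ with $k$ unitary and $\eta$ Hermitian, we call $|\eta|$ the pointwise distance between $\gamma_1$ and $\gamma_2$. The next lemma goes back to Donaldson \cite{Do}.

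\begin{lemma}\label{lem:compare}{\rm(Comparison)}
Let $\gamma_2=ke^\eta\gamma_1$, and let $e_1,e_2$ be the errors. With $\Delta=d^*d$, we have weakly
\[
\Delta|\eta|\le|\mu(\gamma_1x)|+|\mu(\gamma_2x)|,\qquad(\partial_t+\Delta)|\eta|\le|e_1|+|e_2|.
\]
If $\delta(t)=\|e_1\|_{L^2}+\|e_2\|_{L^2}$, then
\begin{gather*}
\tfrac12\tfrac d{dt}\|\eta\|^2_{L^2}\le-\int_0^1H_{e^{s\eta}\gamma_1x}(\eta)\,ds+\delta\|\eta\|_{L^2},\\
\sup|\eta(t)|\le\sup|\eta(t_0)|+C\Big(\sup_{[t_0,t]}\delta+\int_{t_0}^t\delta\Big).
\end{gather*}
\end{lemma}
\begin{proof}
Put $y=\gamma_1x$. Pointwise, $\lan\mu(e^\eta y)-\mu(y),\eta\ran=\int_0^1\lan\Delta_{e^{s\eta}y}\eta,\eta\ran ds$, and this is at least $|\eta|\Delta|\eta|$ by Kato's inequality. The first variation of distance gives $\frac12\partial_t|\eta|^2=-\lan\mu(e^\eta y)-\mu(y),\eta\ran+\lan k^{-1}e_2k-e_1,\eta\ran$. The first three inequalities follow. The last follows from the bound $C(1+t^{-1/2})$ for the heat operator $L^2\to L^\infty$.
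\end{proof}

Let $M_x$ be the Kempf-Ness functional \cite{Mundet}. It satisfies $\frac d{ds}M_x(e^{s\eta}g)=\lan\mu(e^{s\eta}gx),\eta\ran$ for Hermitian $\eta$, so it is geodesically convex, and it decreases along the flow at the rate $\cE$. Two flow lines in one orbit stay a bounded distance apart, and $\mu$ is bounded on both. So their values of $M_x$ differ by a bounded amount. Hence the limit $\cE_\infty(x)$ of $\cE$ along the flow is constant on the orbit, which gives
\begin{equation}\label{eq:inf}
\cE_\infty(x)=\inf_g\cE(gx).
\end{equation}

A pair $c$ is {\em critical} if $I_c\mu(c)=0$. By \cite[Theorem 1.2]{V}, along some sequence of times the connections converge weakly in $H^2$ modulo gauge, and the principal component of the limit is critical. By elliptic estimates the normalized sections $\phi$ then subconverge to a non-zero limit. So every flow line has a critical pair as a limit point modulo unitary gauge. By elliptic regularity we may take this pair to be smooth.

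If $\mu$ tends in $L^2$ to a central constant $\lambda$, then {\em every} sequence of times tending to infinity has such a limit point $c$, and $\mu(c)=\lambda$. Indeed, Uhlenbeck compactness \cite{Uh} gives weak convergence of the connections, and hence uniform convergence of the sections. The curvatures then converge strongly in $L^2$, which gives strong convergence in the Coulomb gauge of the limit.

\subsection{Slices}\label{subsec:slice}
Let $c=(A_c,\phi_c)$ be a smooth pair. Its unitary stabilizer $K_c$ is a compact Lie group of parallel gauge transformations. We twist its action on sections by a character, so that it fixes $\phi_c$. Let $K_R$ be the identity component of $K_c$, and $R$ the complexification of $K_R$. Let $\fr$ be the Lie algebra of $R$, and $\fp_R=\ker\Delta_c$ its Hermitian part. For $\nu=(a,\psi)$ write $c+\nu=(\delbar_{A_c}+a,\phi_c+\psi)$. The group $R$ acts linearly on $\nu$, and $|\nu|$ denotes a $K_c$-invariant $W^{1,2}\times W^{2,2}$ norm. Put $\fs(x)=\ker I_x$. Its dimension depends only on the complex gauge class of the underlying gauged map.

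By Serre duality, forms supported in any open set represent all of $H^1(P(\fg))$. So the image of $\delbar_{A_c}$ has a finite dimensional $K_c$-invariant complement consisting of smooth forms that vanish near the zeros of $\phi_c$. Let $\cS$ be the space of $(a,\psi)$ with $a$ in this complement and $\psi$ $L^2$-orthogonal to $H^0(P(\fg))\phi_c+\C\phi_c$. It is preserved by $K_c$ and $R$, and it is complementary to the linearized action at $c$ of gauge transformations and scalars. By the inverse function theorem,
\begin{equation}\label{eq:chart}
(\beta,\nu)\mapsto e^\beta(c+\nu),\qquad\beta\perp\fs(c),\quad\nu\in\cS,
\end{equation}
is a $K_c$-equivariant chart near $c$. The set of small $\nu\in\cS$ with $|\nu|\le\delta$ for which $c+\nu$ is a pair is compact and consists of smooth elements, by ellipticity.

\begin{lemma}\label{lem:drop}
Let $c+\nu$ be a pair with $\nu\in\cS$ small. If $\nu$ is not fixed by $R$, then $\dim\fs(c+\nu)<\dim\fs(c)$.
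\end{lemma}
\begin{proof}
Suppose $\beta+\zeta\in\fs(c+\nu)$ with $\beta\perp\fs(c)$ and $\zeta\in\fr$. Then $\beta+\zeta$ acts on the section by a constant $s$. The linearized action of $(\beta,-s)$ at $c$, plus $\zeta\nu$, has norm $O((|\beta|+|s|)|\nu|)$. These two terms lie in complementary subspaces, so $\beta=0$ and $\zeta\nu=0$. Thus the projection $\fs(c+\nu)\to\fs(c)$ is injective, and its image misses every $\zeta\in\fr$ with $\zeta\nu\ne0$.
\end{proof}

We also note that if $\nu^0$ and $\nu$ are small and $|\phi_c+\psi^0|\ge|\phi_c|$, then
\begin{equation}\label{eq:holder}
\|\mu(c+\nu^0+\nu)-\mu(c+\nu^0)\|_{L^2}\lesssim|\nu|^\eps.
\end{equation}
Indeed, the terms involving $\Phi$ differ pointwise by at most $C\min(1,|\psi|/|\phi_c|)$, and $\phi_c$ vanishes to finite order.

\section{Reduction to a finite dimensional flow}\label{sec:red}

\subsection{Degeneration to a critical pair}
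Let $c$ be critical and $\lambda=\mu(c)$. Then $\lambda$ is a central element of $\fr$. Every $\nu$ splits as $\nu^++\nu^0+\nu^-$ into the parts that grow, stay fixed and decay under $e^{-t\lambda}$. The parallel section $\lambda$ reduces the structure group to its centralizer, and $\phi_c$ lies in one of its eigenbundles. Gauged maps for this centralizer and this eigenspace form the {\em reduced problem}, in which $\lambda$ is a central constant. The $\lambda$-fixed part of \eqref{eq:chart} is the corresponding chart for the reduced problem.

\begin{proposition}\label{prop:degen}
Every smooth pair $x$ is complex gauge equivalent to a smooth pair $c+\nu^0+\nu^-$, where $c$ is critical, $\cE(c)=\cE_\infty(x)$, $\nu^0\in\cS$ and $0\in\overline{R\nu^0}$. The connection parts of $\nu^0$ and $\nu^-$ vanish near the zeros of $\phi_c$.
\end{proposition}
\begin{proof}
Let $c$ be a critical limit point of the flow line of $x$. Then $x$ is equivalent to $c+\nu_i$ for a sequence $\nu_i\to0$ in $\cS$.

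\step1{$\nu_i^+=0$ for large $i$.}
Otherwise fix a small $\delta>0$ and choose $s_i>0$ with $|e^{-s_i\lambda}\nu_i|=\delta$. A subsequence of $e^{-s_i\lambda}\nu_i$ converges to some $\nu=\nu^+\ne0$. The pair $y=c+\nu$ is a limit of points in the orbit of $x$. By \eqref{eq:inf}, $\cE\ge\cE(c)$ on the orbit of $y$.

By \eqref{eq:holder}, the curve $e^{-t\lambda}$, $t\le0$, has error $O(e^{\eps t})$ for $y$. Run the flow for time $T$ from $e^{T\lambda}y$. By Lemma \ref{lem:compare} it ends at $g_Ty$, with $g_T^{\pm1}$ uniformly bounded. Along the way $\cE$ drops by $O(e^{-\eps T})$, so the path has $L^2$ length $O((Te^{-\eps T})^{1/2})$. Since $e^{T\lambda}y\to c$, the gauged maps underlying $g_Ty$ converge in $L^2$ to that of $c$. Hence $g_T$ is bounded in $W^{1,2}$, and a weak limit is an isomorphism between the gauged maps underlying $y$ and $c$. This contradicts Lemma \ref{lem:drop}, since $\lambda\nu\ne0$.

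So we may assume $x=c+\nu^0+\nu^-$, with $\nu^0$ as small as we like. Then $x^0=c+\nu^0$ is a pair for the reduced problem. Let $g(t)x^0$ be its flow line.

\step2{Along $g(t)x^0$ we have $\mu\to\lambda$ in $L^2$.}
The function $|\mu-\lambda|$ is a subsolution of the heat equation. By \eqref{eq:holder} it is uniformly small for $t\ge1$. Hence $g(t)e^{t\lambda}$ and its inverse grow at most at a small exponential rate. For $g$ in the gauge group of the reduced problem,
\[
M_x(g)-M_{x^0}(g)=\tfrac14\|ga^-g^{-1}\|^2+\tfrac\kappa2\int_\Sigma\log\Big(1+\frac{|g\psi^-|^2}{|g(\phi_c+\psi^0)|^2}\Big)+\text{const},
\]
as one sees by differentiating. The right side is bounded along $g(t)$. So $M_x(g(t))=-t\cE_\infty(x^0)+o(t)$, while the $L^2$ distance travelled by $g(t)$ is at most $t\cE_\infty(x^0)^{1/2}+o(t)$. By convexity of $M_x$, we get $\cE(gx)\ge\cE_\infty(x^0)$ for every complex gauge transformation $g$. Thus $\cE_\infty(x^0)\le\|\lambda\|^2$. In the reduced problem $\lan\mu,\lambda\ran$ is a topological constant, equal to $\|\lambda\|^2$. Therefore $\|\mu-\lambda\|^2=\cE-\|\lambda\|^2\to0$.

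\step3{Choice of $c$.}
We work in the reduced problem. All limit points of $g(t)x^0$ have $\mu=\lambda$, so they satisfy $\fs=\fr$. Now let $c$ be a limit point for which $\dim\fr$ is least. Let $d(t)$ be the infimum of the distances from $c$ to the unitary gauge transforms of $g(t)x^0$, and fix a small $\delta>0$. While $d(t)\le\delta$, the pair has a coordinate $\nu(t)\in\cS$, by \eqref{eq:chart}.

On any time interval where $d\le\delta$, the coordinate $\nu(t)$ stays in one orbit of $K_cR$. Indeed, representatives near $c$ at nearby times differ by a complex gauge transformation close to $K_c$. This factors as $e^\beta r$ with $\beta\perp\fr$ small and $r\in K_cR$, and coordinates in \eqref{eq:chart} are unique. In particular, the $R$-fixed part of $\nu(t)$ has constant norm.

Take $t_i\to\infty$ with $d(t_i)\to0$. Suppose that for every $i$ there is a first time $s_i>t_i$ with $d(s_i)=\delta$. We obtain a limit point $c'=e^\beta(c+\nu')$ that is not unitarily equivalent to $c$, and $\nu'$ has no $R$-fixed part. On the other hand $\nu'$ is $R$-fixed, by Lemma \ref{lem:drop} and the choice of $c$. So $\nu'=0$. Then $c$ and $c'$ lie in one orbit and both have $\mu=\lambda$. By \eqref{eq:moment} they are unitarily equivalent, a contradiction.

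Hence $d(t)\le\delta$ for all large $t$, and $\nu(t)$ stays in a single orbit, which has $0$ in its closure. So $x^0$ is equivalent in the reduced problem to $c+\nu^0$, with a new $\nu^0\in\cS$ such that $0\in\overline{R\nu^0}$. The equivalence preserves the space of decaying parts.

Finally, near the zeros of $\phi_c$ we have $a^0=0$. There we can remove $a^-$ by a gauge transformation $\exp(n)$, with $n$ in the decaying subalgebra, by solving a $\delbar$-equation for one weight after another. We cut $n$ off outside small discs. This changes only $\nu^-$.
\end{proof}

\subsection{The model flow}\label{subsec:model}
Let $K_R$ be a compact connected Lie group with complexification $R$, with an invariant inner product on its Lie algebra. A {\em model} is a unitary representation
\[
U=U_0\oplus\bigoplus_{i=1}^{n}\bigoplus_{k=0}^{d_i-1}V_iz^k,
\]
with elements $p=(p_0,p_1(z),\dots,p_n(z))$, together with a function
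\[
\Psi(p)=\kappa_0|p|^2+\sum_{i=1}^n\kappa_i\int_{|z|<1}\log\Big(1+\frac{|p_i(z)|^2}{|z|^{2d_i}}\Big),\qquad\kappa_0,\dots,\kappa_n>0.
\]
The integrals are with respect to Lebesgue measure. For $\zeta\in\fp_R$ put $\partial_\zeta\Psi(p)=\frac d{ds}|_{s=0}\Psi(e^{s\zeta}p)=:\lan\nabla\Psi(p),\zeta\ran$. The {\em model flow} is
\[
r'r^{-1}=-\nabla\Psi(rp).
\]
It is the gradient flow of the convex function $r\mapsto\Psi(rp)$ on $K_R\backslash R$, so it does not increase distances. The following result is proved in Section \ref{sec:model}.

\begin{proposition}\label{prop:model}{\rm(Asymptotics of the model flow)}
Suppose $0\in\overline{Rp}$. There are $r_*\in R$ and finitely many commuting $\xi_1,\xi_2,\ldots\in\fp_R$ such that, for every solution $r(t)$ of the model flow,
\[
r(t)\,r_*^{-1}\exp\Big(-\sum_{k\ge1}\ell_k(t)\xi_k\Big)
\]
converges in $K_R\backslash R$. Further, $\Psi(r(t)p)=O(t^{-1}\log^2t)$.
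\end{proposition}

\subsection{Approximate flow lines}
Let $x=c+\nu^0+\nu^-$ be as in Proposition \ref{prop:degen}, and give $\fp_R$ the $L^2$ inner product.

\begin{proposition}\label{prop:lift}
There are a model and a point $p\in U$ with $0\in\overline{Rp}$ and the following property. For every solution $r(t)$ of the model flow, $r(t)\nu^0\to0$, and there are Hermitian sections $\beta(t)\to0$ in $W^{2,2}$ such that
\[
\gamma(t)=e^{\beta(t)}r(t)e^{-t\lambda}
\]
has error $O(t^{-9/8})$ in $L^2$ for the pair $x$. The bounds are uniform over solutions within a bounded distance of a fixed one.
\end{proposition}
\begin{proof}
Let $W$ be the span of $R\nu^0$. It is finite dimensional, since $R$ acts by parallel endomorphisms. It has no $R$-fixed vector, since $0\in\overline{R\nu^0}$. So for $\nu=(a,\psi)\in W$ the section $\psi$ is pointwise orthogonal to $\phi_c$. Put
\[
\chi=\psi/|\phi_c|,\qquad\varrho^2=|\nu|^2+\int_\Sigma\log(1+|\chi|^2).
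\]
Let $z_i$ be the zeros of $\phi_c$ and $d_i$ their orders. Near $z_i$, choose an $R$-equivariant holomorphic trivialization of $E\otimes\cL$ that is unitary at $z_i$, and a coordinate in which $|\phi_c|\sim|z|^{d_i}$. There $\psi=\sum\psi_kz^k$ is holomorphic. For small $\nu$ and $k<d_i$, we have $|\chi|\gtrsim1$ on a definite part of the disc of radius $|\psi_k|^{1/(d_i-k)}$. Hence $|\psi_k|\lesssim\varrho^{d_i-k}$.

Let $W'\subset W$ be the subspace on which $\chi$ has at most simple poles. Choose an invariant complement $W''$ and write $\nu=\nu'+\nu''$. Then $|\nu''|\lesssim\varrho^2$, and near $z_i$
\begin{equation}\label{eq:poles}
|\chi'|\lesssim\varrho/|z|,\qquad\text{and}\qquad|\chi|\lesssim\varrho/|z|,\quad|\chi''|\lesssim\varrho^2/|z|^2\quad\text{for }|z|\ge\varrho.
\end{equation}
In Steps 1--3 we work in the reduced problem. We put $y=c+\nu$ with $\nu$ small, and let $\zeta\in\fp_R$ be a unit vector.

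\step1{Elimination of the directions orthogonal to $\fp_R$.}
The quantities $\|\mu(y)-\lambda\|_{L^2}$, $H_y(\zeta)^{1/2}$ and $\|\Delta_y-\Delta_c\|_{W^{2,2}\to L^2}$ are all $O(\varrho)$. Uniformly in $\nu$, the map $\beta\mapsto\mu(e^\beta y)$ is smooth from $W^{2,2}$ to $L^2$, with derivative $\Delta_y$ at $0$. By the implicit function theorem there is a Hermitian $\beta=\beta(\nu)\perp\fp_R$ such that
\[
\mu(e^\beta y)=\lambda+\Gamma(\nu),\qquad\Gamma(\nu)\in\fp_R,\qquad\|\beta\|_{W^{2,2}}\lesssim\varrho.
\]
Differentiating this equation along $R$-orbits gives $\|\partial_\zeta\beta\|_{W^{2,2}}\lesssim\varrho$.

\step2{Computation of $\Gamma$.}
By \eqref{eq:moment},
\[
\lan\Gamma,\zeta\ran=\lan\mu(y)-\lambda,\zeta\ran+\int_0^1\re H_{e^{s\beta}y}(\zeta,\beta)\,ds.
\]
The first term is $\partial_\zeta\Psi_0$, where
\[
\Psi_0(\nu)=\tfrac14\|a\|^2+\tfrac\kappa2\int_\Sigma\log(1+|\chi|^2).
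\]
Conjugating by $e^{s\beta}$ as in \eqref{eq:qsc}, we see that the integrand of the second term is $\re H_y(\zeta,\beta)-s\re H_y([\beta,\zeta],\beta)+O(\varrho^3)$. The section $[\beta,\zeta]$ is anti-Hermitian and $\lambda$ is central. So $\re H_y([\beta,\zeta],\beta)=\lan[[\beta,\zeta],\mu(y)-\lambda],\beta\ran=O(\varrho^3)$. Thus
\[
\lan\Gamma,\zeta\ran=\partial_\zeta\Psi_0+\lan\beta,\Delta_y\zeta\ran+O(\varrho^3).
\]

Regard $\nu'$ as the tangent vector $(a',\chi')$ at $c$, of class $L^{4/3}$. Define $B:W'\to L^{4/3}$ by $\lan B\nu',\eta\ran=\re\lan\nu',I_c\eta\ran$; this is the linearization of $\mu$. By \eqref{eq:poles}, the differences $\mu(y)-\lambda-B\nu'$ and $\Delta_y\zeta-B\zeta\nu'$ are pointwise $O(\min(\varrho/|z|,\varrho^2/|z|^2))$ near $z_i$, and $O(\varrho^2)$ elsewhere. So they are $O(\varrho^{3/2})$ in $L^{4/3}$. The inverse of $\Delta_c$ on $\fp_R^\perp$ maps $L^{4/3}$ to $C^0$. Hence $\beta=-\Delta_c^{-1}B\nu'+O(\varrho^{3/2})$ in $C^0$, and
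\[
\lan\beta,\Delta_y\zeta\ran=-\partial_\zeta Q_0(\nu')+O(\varrho^{5/2}),\qquad Q_0(\nu'):=\tfrac12\lan\Delta_c^{-1}B\nu',B\nu'\ran.
\]
Let $Q_1(\nu')=\frac12(Q_0(\nu')+Q_0(i\nu'))$, an invariant Hermitian form. The difference $Q_0-Q_1$ is the real part of a $K_R$-invariant complex quadratic form. It is therefore $R$-invariant, and $\partial_\zeta Q_0=\partial_\zeta Q_1$.

Suppose $\chi'$ has no poles. The images under $I_c$ of the Hermitian and of the anti-Hermitian sections are orthogonal. So $4Q_1(\nu')$ is the squared $L^2$ norm of the projection of $\nu'$ to the image of $I_c$. If $\nu'=I_c\eta$, then $\eta$ is smooth, and we may remove its $R$-fixed part. Then $\eta\phi_c\perp\phi_c$ pointwise, so $\psi'=\eta\phi_c$. Since $\nu'\in\cS$, this forces $\nu'=0$. Therefore
\begin{equation}\label{eq:positive}
Q_1(\nu')<\tfrac14\|\nu'\|^2_{L^2}\qquad\text{for }0\ne\nu'\in W',
\end{equation}
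where the right side is infinite if $\chi'$ has a pole.

\step3{The model.}
Let $P_i$ be the Taylor polynomial of $\psi$ at $z_i$ of degree less than $d_i$, and $\chi_i=P_i/|z|^{d_i}$. Let $\kappa_i$ be $\kappa/2$ times the density of the area form at $z_i$. For small $\delta>0$ define
\begin{align*}
\Psi_\delta(\nu)&=\sum_i\kappa_i\int_{|z|<\delta}\log(1+|\chi_i|^2),\\
Q_\delta(\nu')&=\tfrac14\|a'\|^2+\tfrac\kappa2\int_\Sigma|\chi'|^2-\sum_i\kappa_i\int_{|z|<\delta}|\chi_i'|^2.
\end{align*}
In $Q_\delta$ the integrands are subtracted before integration; their difference is $O(|\nu'|^2/|z|)$. We claim that
\[
\partial_\zeta(\Psi_0-\Psi_\delta)=\partial_\zeta Q_\delta(\nu')+O(\varrho^{5/2}).
\]
The integrands on the left have the form $\lan\zeta\chi,\chi\ran/(1+|\chi|^2)$. On $|z|\ge\varrho^{1/2}$ each differs from the corresponding $\lan\zeta\chi',\chi'\ran$ by $O(\varrho^3/|z|^3)$, by \eqref{eq:poles}. On $|z|\le\varrho^{1/2}$ we have $\chi=(1+O(z))\chi_i+O(\varrho)$ in a unitary frame, so the integrands on both sides of the claim are $O(\varrho^2/|z|)$. Each region contributes $O(\varrho^{5/2})$, which proves the claim.

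Up to $O(\delta)|\nu'|^2$, the form $Q_\delta$ is $\frac14\|\nu'\|^2_{L^2}$ computed outside the discs. These truncated norms increase as $\delta\to0$. By \eqref{eq:positive} and compactness of the unit sphere of $W'$, we can fix $\delta$ so that $Q_\delta-Q_1$ is positive definite.

Let $U_0=W$, let $V_i$ be the fiber of $E\otimes\cL$ at $z_i$, and put $p(\nu)=(\nu,(\delta^{-d_i}P_i(\delta z))_i)$. For small $\kappa_0$ there is an invariant norm on $U_0$ such that $\kappa_0|p(\nu)|^2=(Q_\delta-Q_1)(\nu')+|\nu''|^2$. With the constants $\delta^2\kappa_i$ we obtain a model for which $\Psi(p(\nu))=\kappa_0|p(\nu)|^2+\Psi_\delta(\nu)$. It satisfies
\[
\Psi(p(\nu))\asymp\varrho^2,\qquad\Gamma(\nu)=\nabla\Psi(p(\nu))+O(\varrho^{5/2}).
\]

\step4{The error.}
Take $p=p(\nu^0)$ and $\beta(t)=\beta(r(t)\nu^0)$. By Proposition \ref{prop:model}, $\varrho^2=O(t^{-1}\log^2t)$ and $r(t)^{\pm1}$ grows at most polynomially. Since $|\nabla\Psi|\lesssim\varrho^2$, Step 1 gives $\Herm(\gamma'\gamma^{-1})=-\lambda-\nabla\Psi+O(\varrho^3)$. Also $\gamma x=e^\beta(c+r\nu^0+re^{-t\lambda}\nu^-)$, and the last term decays exponentially in every $C^k$ norm. As in \eqref{eq:holder}, $\mu(\gamma x)=\lambda+\Gamma+O(e^{-\eps t})$ in $L^2$. So the error is $O(\varrho^{5/2}+e^{-\eps t})=O(t^{-9/8})$. A bounded change of $r$ changes $\varrho$ by a bounded factor, which gives the uniformity.
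\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{Asymptotics of flow lines}
\begin{proof}[Proof of Theorem \ref{thm:asymp}]
Represent the orbit by $x=c+\nu^0+\nu^-$ as in Proposition \ref{prop:degen}, and let $(A_\infty,u_\infty)$ be the gauged map underlying $c$. With $r_*$ and $\xi_k$ from Proposition \ref{prop:model}, put
\[
\xi_0=-\lambda,\qquad\Xi(t)=\sum_{k\ge0}\ell_k(t)\xi_k,\qquad x_*=r_*x.
\]
By Propositions \ref{prop:model} and \ref{prop:lift}, $e^{\Xi(t)}x_*\to c$ smoothly.

Let $g(t)x$ be any flow line in the orbit. Let $\gamma$ be the curve attached by Proposition \ref{prop:lift} to a solution $r$ of the model flow, and write $g=ke^\eta\gamma$. By Lemma \ref{lem:compare} and \eqref{eq:qsc}, $\sup|\eta|$ is bounded and $\int^\infty H_{\gamma x}(\eta)\,dt<\infty$. Choose $t_n\to\infty$ along which $H_{\gamma x}(\eta)\to0$. Since $\gamma x\to c$, the sections $\eta(t_n)$ are bounded in $W^{1,2}$. A subsequence converges in $L^2$ to a Hermitian $\eta_\infty$ with $I_c\eta_\infty=0$, that is, $\eta_\infty\in\fp_R$.

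Let $r_n$ be the solution of the model flow on $[t_n,\infty)$ with $r_n(t_n)=e^{\eta_\infty}r(t_n)$. It stays within distance $|\eta_\infty|$ of $r$. Let $\gamma_n$ be the attached curve. The pointwise distance between $g(t_n)$ and $\gamma_n(t_n)$ tends to zero in $L^2$. By the first inequality of Lemma \ref{lem:compare} its Laplacian is bounded above by a bounded sequence in $L^2$, so it tends to zero uniformly. By the last inequality of that lemma,
\[
\sup_{t\ge t_n}\sup_\Sigma\dist(g(t),\gamma_n(t))\to0\qquad\text{as }n\to\infty.
\]
For each $n$, the curve $\gamma_n(t)r_*^{-1}e^{-\Xi(t)}$ converges uniformly to a point of $K_R\backslash R$, by Proposition \ref{prop:model}. These points form a Cauchy sequence. Let $b\in R$ represent its limit. Then
\[
k_tg(t)=h_t\,b\,e^{\Xi(t)}r_*,
\]
with $k_t$ unitary and $h_t$ positive Hermitian, and $h_t\to\Id$ uniformly.

It remains to improve the convergence of $h_t$. The pairs $y_t=be^{\Xi(t)}x_*$ converge smoothly to $c$. The curvature of $h_ty_t$ is uniformly bounded, because $|\mu|$ is. By Uhlenbeck compactness, there are unitary $k'_t$ such that the connections of $k_t'h_ty_t$ are bounded in $W^{1,p}$. The $\delbar$-equation satisfied by $k_t'h_t$ then bounds it in $W^{2,p}$. So $h_t^2=(k_t'h_t)^*(k_t'h_t)$ is bounded in $W^{2,p}$, and $h_t\to\Id$ in $C^1$. Hence $\mu(h_ty_t)\to\lambda$ weakly. The $L^2$ norms converge, since $\cE_\infty(x)=\|\lambda\|^2$, so the convergence is strong in every $L^p$. The curvatures of $h_ty_t$ and of $y_t$ therefore have the same limit in $L^p$. By the transformation law of the curvature, the Laplacian of $h_t^2$ tends to zero in $L^p$. Thus $h_t\to\Id$ in $W^{2,p}$.
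\end{proof}

\subsection{The bubbles}
\begin{proof}[Proof of Theorem \ref{thm:gromov}]
Let $Z$ be the set of zeros of $\phi_c$. Part (1) follows from Theorem \ref{thm:asymp}, since $e^{\Xi(t)}x_*\to c$ and $b$ fixes $c$. As $h_t\to\Id$ in $C^1$, it suffices to find the bubbles of $e^{\Xi(t)}x_*$ and then apply $b$. This also proves the last assertion of the theorem.

Let $z_0\in Z$ be a zero of order $d$. Near $z_0$ the connection of $x_*$ is $A_c$, and its section $\phi_*$ is holomorphic and nowhere zero. Decompose $\phi_*$ under a maximal torus of $R$ whose Lie algebra contains the $\xi_k$. In an equivariant holomorphic trivialization, the non-zero components are $\phi_w=z^{n_w}(e_w+O(z))$, with $e_w\ne0$ of weight $w$. We know that $\sum_we^{w(\Xi(t))}\phi_w\to\phi_c$. So $\phi_0=\phi_c$ and $n_0=d$, while $w(\Xi(t))\to-\infty$ for the other $w$. Also $\min_wn_w=0$.

Consider the convex piecewise linear function of $y=\log|z|\le0$,
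\[
f_t(y)=\max_w\big(w(\Xi(t))+n_wy\big).
\]
It has slope $d$ near $0$ and slope $0$ near $-\infty$. A linear combination of the $\ell_k$ is either zero or tends to $\pm\infty$. So, for large $t$, the corners of $f_t$ are fixed linear combinations $y_1(t)>\dots>y_r(t)$ of the $\ell_k$, with $y_1\to-\infty$ and $y_l-y_{l+1}\to\infty$. The set $F_l$ of weights attaining the maximum at $y_l$ is independent of $t$, and the other weights fall short by amounts tending to infinity. With $\rho_l=e^{y_l}$ we get
\[
e^{-f_t(y_l)}\big(e^{\Xi(t)}\phi_*\big)(\rho_lz)\longrightarrow\sum_{w\in F_l}z^{n_w}e_w
\]
locally uniformly on $\C$. The vectors $e_w$ are independent. So the limit has no zero on $\C\setminus\{0\}$, and none at $0$ if $l=r$. It defines a sphere $\sigma_l$, whose degree is the jump of the slope of $f_t$ at $y_l$.

For $w,w'\in F_l$ we have $n_w-n_{w'}=(w-w')(-\Xi(t)/y_l(t))$. So the linear system $(w-w')(\zeta)=n_w-n_{w'}$ has a real solution, and hence a rational one. A multiple of that solution is a one-parameter subgroup, and it has an orbit which is dense in the image of $\sigma_l$. This proves part (2).

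Put $y_0=0$ and let $0\le l<r$. On $[y_{l+1}+\log T,\,y_l-\log T]$, the terms whose lines contain this edge of the graph dominate all others, by a factor of at least $T$. So the image of this neck is within $O(1/T)+o(1)$ of the point $[\sum e_w]$, where the sum is over those terms. This point is $\sigma_{l+1}(\infty)$. It is also $\sigma_l(0)$ if $l\ge1$, and $u_\infty(z_0)$ if $l=0$. Finally, the degrees of the spheres over $z_0$ add up to $d$, and $\deg\cL-\deg u_\infty$ is the number of zeros of $\phi_c$, counted with multiplicity. This proves part (3).
\end{proof}

\begin{remark}\label{rem:example}
Let $K=U(1)$ act on $V=\C^2$ with weights $0$ and $1$. Let $\phi=(\phi_0,\phi_1)$ be nowhere zero, and suppose $\phi_0$ has at least one zero and only simple zeros. Choose $\tau$ so that $\int_\Sigma\mu(A,(\phi_0,0))=0$. After a complex gauge transformation, $c=(A,(\phi_0,0))$ is a vortex, $R=\C^*$, and $\nu^0=(0,(0,\phi_1))$. Writing $r=e^s$, we find that the model flow is an equation $-s'\asymp|s|e^{2s}$ as $s\to-\infty$. So $e^s\asymp(t\log t)^{-1/2}$, and a sphere of degree one bubbles off at each zero of $\phi_0$ at the scale $(t\log t)^{-1/2}$.
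\end{remark}

\section{Asymptotics of the model flow}\label{sec:model}

In this section we prove Proposition \ref{prop:model}. Constants are independent of $t$, and $o(\cdot)$ refers to $t\to\infty$, possibly along a sequence. The term {\em definable} is explained in the appendix. We write $\mu=\nabla\Psi$ and $v_i^p(z)=(z^{d_i},p_i(z))\in\C\oplus V_i$. For $\eta\in\fr$ put
\[
H_p(\eta)=4\kappa_0|\eta p|^2+4\sum_i\kappa_i\int\frac{|\eta v_i^p|^2|v_i^p|^2-|\lan\eta v_i^p,v_i^p\ran|^2}{|v_i^p|^4}.
\]
Then \eqref{eq:moment} and \eqref{eq:qsc} hold in this setting, and the error of a curve in $R$ is defined as before.

\subsection{Sizes of vectors}
A {\em background} is a bounded curve $w(t)=e^{\xi(t)}p'$ in $U$, with $\xi(t)$ in a fixed abelian subspace of $\fp_R$. Each weight component of $p'_i(z)$ is comparable to a power of $|z|$ near $0$. Hence, uniformly in $t$,
\[
|v_i^w(z)|\asymp\omega_i(|z|),\qquad\omega_i(r):=r^{d_i}+\sum_k|w_{ik}|r^k.
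\]
For $n\in U$ write $|n/w|$ for the function $|n_i(z)|/|v_i^w(z)|$ on the $i$-th disc. Let $\int$ denote the sum of the integrals over the discs, with weights $\kappa_i$. The {\em size} of $n$ is
\[
D_w(n)=\kappa_0|n|^2+\int\log(1+|n/w|^2).
\]
Let $\alpha$ index the {\em blocks} $U_0$ and $V_iz^k$ of $U$. The size of the component $n_\alpha$ is a function $D_\alpha(|n_\alpha|)$ of its norm. Given $m(t)>0$, {\em thresholds} are numbers $\theta_\alpha(t)$ with $D_\alpha(\theta_\alpha)\asymp m$. The {\em normalized vector} is $\hat n=\theta^{-1}n=(n_\alpha/\theta_\alpha)_\alpha$.

\begin{lemma}\label{lem:size}
Let $w$ be a background.
\begin{enumerate}
\item $D_w(n)\asymp\sum_\alpha D_\alpha(|n_\alpha|)$, and $M^\eps D_w(n)\lesssim D_w(Mn)\le M^2D_w(n)$ for $M\ge1$. In particular, $D_w(n)/m$ is bounded, tends to zero, or tends to infinity, exactly when $|\hat n|$ does.
\item Suppose $D_w(n)\lesssim m$ and $n_i(z)\perp w_i(z)$ for all $i,z$. Then for all $\nu\in U$,
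\[
|\nu|^2+\int\frac{|\nu/w|^2}{(1+|n/w|^2)^2}\gtrsim m|\hat\nu|^2,\qquad D_{w+n}(\nu)\gtrsim m\min(1,|\hat\nu|^2).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a circle $|z|=r$, a polynomial of bounded degree is comparable to $\max_k|n_{ik}|r^k$ on a set of definite angular measure. This gives the first claim. The upper bound for $D_w(Mn)$ is concavity of the logarithm. For the lower bound, let
\[
I(s)=\int_0^1\log\big(1+s^2r^{2k}/\omega(r)^2\big)\,r\,dr.
\]
Since $\omega(2r)\le2^d\omega(r)$, substituting $2r$ for $r$ gives $I(2^{d+1}s)\ge4I(s)-Cs^2$. So, for large $C'$, the function $I(s)+C's^2\asymp D_\alpha(s)$ grows by a factor of at least $4$ when $s$ is multiplied by $2^{d+1}$.

(2) By homogeneity and concavity we may assume $|\hat\nu|=1$, so that $D_w(\nu)\asymp m$. For $M\geq2$, the set where $|\nu/w|+|n/w|\ge M$ contributes to $D_w(\nu)$ at most
\[
C\log M\,\big(D_w(\nu/M)+D_w(n/M)\big)\lesssim M^{-\eps}(\log M)\,m.
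\]
Fix $M$ so that this is less than $D_w(\nu)/2$. Off that set all the integrands in question are comparable.
\end{proof}

\begin{lemma}\label{lem:force}
Suppose a connected reductive subgroup $R'\subset R$, stable under $*$, fixes the background $w$, and $n$ has no $R'$-fixed component. Write $D=D_w$.
\begin{enumerate}
\item Let $\zeta\in\fr'$. If $|\zeta|\le1$, then $H_{w+n}(\zeta)\lesssim D(\zeta n)$. If $D(n)\lesssim m$, then $H_{w+n}(\zeta)\gtrsim m|\zeta\hat n|^2$.
\item Let $g$ lie in a compact subset of $R$, let $\eta\in\fp_R$ be a unit vector, and put $\tilde\eta=g^{-1}\eta g$. Then
\begin{multline*}
|\lan\mu(g(w+n))-\mu(gw),\eta\ran|\\
\lesssim D(n)^{1/2}\big(H_w(\tilde\eta)^{1/2}+D(\tilde\eta n)^{1/2}\big)+D(n)\sup_{i,z}\frac{|\tilde\eta v_i^w|}{|v_i^w|}.
\end{multline*}
\end{enumerate}
\end{lemma}
\begin{proof}
Both $n$ and $\zeta n$ are pointwise orthogonal to $w$. So the integrand of $H_{w+n}(\zeta)$ lies between $|\zeta n/w|^2/(1+|n/w|^2)^2$ and $|\zeta n/w|^2/(1+|n/w|^2)$. With Lemma \ref{lem:size}, this gives (1).

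For (2), put $v=gv_i^w$, $\tilde n=gn_i$ and $c=\lan\eta v,v\ran/|v|^2$. The integrand on the left is twice
\[
\frac{2\re\lan(\eta-c)v,\tilde n\ran+\lan\eta\tilde n,\tilde n\ran-c|\tilde n|^2}{|v+\tilde n|^2}.
\]
Here $|v+\tilde n|^2\asymp|v|^2+|\tilde n|^2$, and $|(\eta-c)v|^2/|v|^2$ is the integrand of $H_{gw}(\eta)$. Now apply the Cauchy-Schwarz inequality and \eqref{eq:qsc}. The term $\kappa_0|p|^2$ is treated in the same way.
\end{proof}

\subsection{Construction of the levels}
Let $\Lambda_0$ be the span of $\ell_1,\ell_2,\dots$. We construct inductively:
\begin{itemize}
\item connected reductive groups $R=R_1\supset R_2\supset\cdots$, with maximal compact subgroups $K_j\subset K_R$, Lie algebras $\fr_j$ and Hermitian parts $\fp_j$;
\item definable, positive, non-integrable {\em rates} $1=m_0\gg m_1\gg\cdots$;
\item curves $\xi^j\in\fp_j'\otimes\Lambda_0$ with commuting values.
\end{itemize}
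Here $\fr_j'$ is the subalgebra of elements that commute with $\fr_j$ and are orthogonal to it, and $\fp_j'$ is its Hermitian part. Let $p^j$ be the $R_j$-fixed component of $p$. Put $w_j=e^{\xi^j}p^j$, $D^j=D_{w_j}$ and
\[
f_j(t,y)=D^j\big(ye^{\xi^j}(p-p^j)\big)=\Psi(ye^{\xi^j}p)-\Psi(w_j),\qquad y\in K_j\backslash R_j.
\]
This function is definable and convex in $y$, and $|\nabla f_j|\lesssim f_j$. We require:
\begin{itemize}
\item[$(*_j)$] $w_j$ is bounded, and there is a definable curve $y_*(t)$ in $R_j$ such that $f_j(t,y_*)=o(m_{j-1})$ and $\dist(1,y_*)=o(\int^tm_{j-1})$.
\end{itemize}
For $j=1$ we have $p^1=0$, and we take $\xi^1=0$. By the Hilbert-Mumford criterion there is $\eta\in\fp_R$ with $e^{s\eta}p\to0$, and $y_*=e^{\eta\log t}$ verifies $(*_1)$.

\begin{lemma}\label{lem:level}{\rm(Passing to the next level)}
Assume $(*_j)$, and suppose $f_j(t,1)$ is not integrable. After replacing $p$ by a point of $R_jp$, there are $R_{j+1}$, $m_j$ and $\xi^{j+1}$ satisfying $(*_{j+1})$, thresholds $\theta$ for $(w_j,m_j)$, an element $\lambda_j\in\fp_j$ and a vector $q_j\in U$, such that the following hold.
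\begin{enumerate}
\item $\lan\zeta q_j,q_j\ran=-\lan\lambda_j,\zeta\ran$ for all $\zeta\in\fp_j$.
\item $K_{j+1}$ is the identity component of the stabilizer of $q_j$ in $K_j$, and $K_{j+1}\ne K_j$. The stabilizer of $q_j$ in $\fr_j$ is an orthogonal sum $\fr_{j+1}\oplus\fu_j$, where $\fu_j$ consists of nilpotent elements.
\item $\xi^{j+1}-\xi^j$ takes values in $\fp_j$ and has derivative $m_j\lambda_j+o(m_j)$.
\item The operator $\Theta_j=\theta^{-1}e^{\xi^{j+1}}$ fixes $q_j$, and $\Theta_j(p^{j+1}-p^j)\to q_j$.
\item The subspace $S_j=(\fr_jq_j)^\perp$ contains $p-p^j-q_j$, and is preserved by $R_{j+1}$ and $\Theta_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
\step1{The rate.}
Write $f=f_j$. Let $F(t,\rho)$ be the norm of $\nabla f(t,\cdot)$ at a minimum of $f(t,\cdot)$ on the closed ball of radius $\rho$ about $1$. By convexity it does not depend on the minimum chosen, and it is continuous and definable. Solve $\rho'=F(t,\rho)$ with a positive initial value. By the appendix we may assume that $\rho(t)$ is definable. Let $y(t)$ be a definable minimum on the ball of radius $\rho(t)$, and put $m=f(t,y(t))$. Then $\rho'\lesssim m$. If $m$ were integrable, then $\rho$ would be bounded and $f(t,1)\asymp m$ would be integrable. So $m$ is not integrable. By convexity, $y$ minimizes $f+\rho'\dist(1,\cdot)$, that is,
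\begin{equation}\label{eq:lagrange}
f(t,\tilde y)+\rho'\dist(1,\tilde y)\ge m+\rho'\rho\qquad\text{for all }\tilde y\in R_j.
\end{equation}

\step2{A path in a flat.}
Take a definable Cartan decomposition $y=e^{\zeta(t)}k(t)$, and let $k_\infty=\lim k(t)$. Every non-zero weight component of $k_\infty(p-p^j)_\alpha$ is comparable to the same component of $k(t)(p-p^j)_\alpha$. So, by Lemma \ref{lem:size}, $f(t,e^\zeta k_\infty)\lesssim m$. Replace $p$ by $k_\infty p$.

Choose a linear complement $\Lambda\supset\Lambda_0$ to the bounded germs in the space of definable germs. Changing $\zeta$ by a bounded amount, we may assume that its coordinates lie in $\Lambda$. Choose thresholds with $\log\theta_\alpha\in\Lambda$, and put $\Theta=\theta^{-1}e^{\xi^j+\zeta}$. Each eigenvalue of $\Theta$ is identically $1$, or tends to $0$ or $\infty$. Since $\Theta(p-p^j)$ is bounded, it converges to a vector $q$, and $\Theta q=q$.

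Let $\lambda=\lim\zeta'/m$. If $\rho$ is bounded, then $\rho'=o(m)$ and $\lambda=0$. Otherwise, l'H\^opital's rule gives $\lambda=\lim(\rho'/m)(\zeta/\rho)$. We draw two conclusions from \eqref{eq:lagrange}.
\begin{itemize}
\item[(S0)] If $\lambda=0$, then $0\notin\overline{R_jq}$.
\item[(S1)] If $\eta\in\fp_j$ commutes with the values of $\zeta$, and $e^{s\eta}q$ is bounded for $s>0$, then $\lan\lambda,\eta\ran\ge0$.
\end{itemize}
For (S0), take $\tilde y=ge^\zeta$ with $g$ fixed. We get $f(t,\tilde y)\ge m-o(m)$, so $|gq|$ is bounded below independently of $g$. For (S1), take $\tilde y=e^{\zeta+s\eta}$, divide by $m$, and let $t\to\infty$. We get $s\lan\lambda,\eta\ran\ge-C$ with $C$ independent of $s$.

Next we show that $m=o(m_{j-1})$. Suppose instead that $m\gtrsim m_{j-1}$. Then $f(t,y_*)=o(m)$, so $\rho<\dist(1,y_*)=o(\int^tm)$. Hence $\rho'=o(m)$ and $\lambda=0$. By (S0), some $R_j$-invariant polynomial vanishes at $0$ and not at $q$. But it takes the same value at $\Theta(p-p^j)\to q$ as at a normalized vector of size $o(m)$, given by $y_*$. This is a contradiction. We set $m_j=m$ and $\lambda_j=\lambda$.

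\step3{Balancing $q$.}
Let $\fa\subset\fp_j$ be an abelian subspace spanned by the values of $\zeta$ and by some elements annihilating $q$. Let $\fl$ be its centralizer in $\fr_j$. From now on we use (S1) only for $\eta\in\fl$. Enlarge $\fa$ until it contains the space $\fa_1$ of all Hermitian elements of $\fl$ that annihilate $q$. By (S1), $\lambda\perp\fa_1$. Consider the geodesically convex function
\[
e^\eta\mapsto\tfrac12|e^\eta q|^2+\lan\lambda,\eta\ran,\qquad\eta\in\fl\cap\fp_j,\quad\eta\perp\fa_1.
\]

Suppose it is not proper. Then it is bounded above on a ray $e^{s\eta}$. So $\tilde q=\lim e^{s\eta}q$ exists, and $\lan\lambda,\eta\ran=0$ by (S1). Replace $\zeta$ by $\zeta+s(t)\eta$, where $s\in\Lambda$ tends to $+\infty$ so slowly that $s'=o(m)$ and the components of $\Theta(p-p^j)$ that tended to zero still do so. This replaces $q$ by $\tilde q$ and keeps $\lambda$. Add $\eta$ to $\fa$. Property (S0) persists, since $\tilde q\in\overline{R_jq}$. So does (S1): if $\eta_1$ commutes with $\fa$ and $e^{s\eta_1}\tilde q$ is bounded, then $e^{s(M\eta+\eta_1)}q$ is bounded for large $M$. The dimension of $\fa_1$ has increased, so after finitely many repetitions the function is proper.

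It then has a minimum $g$, which commutes with $\Theta$. Replace $p,q$ by $gp,gq$. Then (1) holds for Hermitian $\zeta\in\fl$. Since $\Theta q=q$, each element of $\fa$ acts on $q$ in the same way as some Hermitian operator commuting with $R_j$. So the functional $\eta\mapsto\lan\eta q,q\ran$ is invariant under $\exp(i\fa)$, and (1) holds on all of $\fp_j$. For the same reason, $\operatorname{ad}\fa$ preserves the stabilizer $\fs$ of $q$ in $\fr_j$.

By (1) or (S0), $q\ne0$. As $q$ has no $R_j$-fixed component, $K_{j+1}\ne K_j$. If $[\lambda,\eta]=a\eta$, then (1) gives $|\eta q|^2-|\eta^*q|^2=a|\eta|^2$. So only eigenvalues $a\le0$ occur in $\fs$, and the part with $a=0$ is stable under $*$. This proves (2).

\step4{The slice.}
Put $S=(\fr_jq)^\perp$. The map $(\beta,\nu)\mapsto e^\beta(q+\nu)$, for $\beta\in\fr_j\cap\fs^\perp$ and $\nu\in S$, is a chart near $q$. It is equivariant under all the operators $\Theta(t)$. For $t\ge t_0$ the vector $\Theta(t)(p-p^j)$ has small coordinates $(\beta(t),\nu(t))$, which tend to zero. By equivariance and uniqueness of coordinates, $\Theta(t)^{-1}\nu(t)$ is locally constant in $t$. Replace $p-p^j$ by $q+\Theta(t_0)^{-1}\nu(t_0)$, which lies in the same $R_j$-orbit. Now $p-p^j-q\in S$, and we still have $\Theta(p-p^j)\to q$.

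Write $\zeta=\zeta^\perp+\zeta^\parallel$, with $\zeta^\parallel\in\fp_{j+1}$ and $\zeta^\perp\perp\fp_{j+1}$. Since $\zeta$ normalizes $\fr_{j+1}$, the part $\zeta^\perp$ commutes with $\fr_{j+1}$, and its values commute with each other. Put $\xi^{j+1}=\xi^j+\zeta^\perp$ and $q_j=q$. By (1), $\lambda\perp\fp_{j+1}$, so $(\zeta^\parallel)'=o(m)$. Now (3), (4) and (5) follow. The curve $w_{j+1}$ is bounded by (4). Finally, $D^{j+1}\le D^j$ and $\Theta(p-p^{j+1})\to0$, so $y_*=e^{\zeta^\parallel}$ verifies $(*_{j+1})$.

\step5{The coordinates of $\zeta^\perp$ lie in $\Lambda_0$.}
Put $x_\alpha=\log\theta_\alpha$. We first claim that
\begin{equation}\label{eq:logD}
\log m=a_\alpha x_\alpha+b_\alpha+e_\alpha\log(1+|L_\alpha|)+O(1),
\end{equation}
with $a_\alpha>0$, $b_\alpha\in\Lambda_0$, $e_\alpha\in\{0,1\}$ and $L_\alpha\in\R x_\alpha+\Lambda_0$.

This is clear for $U_0$. For the block $V_iz^k$ put $y=\log r$. Up to a bounded amount, $\log\omega_i$ is a maximum of linear functions of $y$ with integer slopes and constant terms in $\Lambda_0$. So
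\[
m\asymp e^{2x_\alpha}+\int_{-\infty}^0e^{2y}\log(1+e^{2u(y)})\,dy.
\]
Here $u$ is concave and piecewise linear, $u-x_\alpha$ has the form just described up to sign, the corners of $u$ lie in $\Lambda_0$, and $u(0)<0$. If $u$ is positive somewhere, let $y_0$ be its largest zero. Then $y_0\in ax_\alpha+\Lambda_0$ with $a>0$, and the range $y\le y_0$ contributes $\asymp e^{2y_0}$. On the rest of the line the integrand is $\asymp e^{2y+2u}$. Up to terms comparable to neighboring ones, each linear piece contributes the value at one of its endpoints, multiplied by $1+\text{length}$ if $y+u$ is constant on it. These endpoint values are $e^{2y_0}$ or have logarithm in $2x_\alpha+\Lambda_0$. One contribution eventually dominates, which gives \eqref{eq:logD}.

Let $L_0=\lan\lambda,\zeta\ran$. It is zero if $\lambda=0$, and otherwise $L_0'\sim|\lambda|^2m$. From $\Theta q=q$ and (1) we get
\begin{equation}\label{eq:balance}
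\sum_\alpha|q_\alpha|^2x_\alpha\in-L_0+\Lambda_0.
\end{equation}
Call a germ $L$ {\em good} if it is bounded or asymptotic to a multiple of some $\ell_k$, $k\ge1$. In that case $\log(1+|L|)\in\Lambda_0+O(1)$. We show that $L_0$ and all the $L_\alpha$ are good. If not, let $L$ be one of fastest growth among those that are not, and take $L=L_0$ if possible. Then \eqref{eq:logD} and \eqref{eq:balance} give
\begin{equation}\label{eq:ode}
\log m=a-cL_0+o(L),\qquad a\in\Lambda_0,\quad c>0.
\end{equation}

Suppose $L=L_0$. Then $(e^{(c-\delta)L_0})'\lesssim e^a\lesssim(e^{(c+\delta)L_0})'$ for every small $\delta>0$. Integrating gives $cL_0\sim\log\int^te^a$. Now $e^a$ is a product of powers of $t,\ell_1,\ell_2,\dots$, so its divergent integral is comparable to another such product. Hence $L_0$ is good, a contradiction.

Suppose $L\ne L_0$. Then either $L_0=o(L)$, or $L_0$ is good and unbounded. In the second case $m\asymp\ell_k'=e^{-\ell_1-\dots-\ell_k}$ for some $k$. In both cases $\log m\in\Lambda_0+o(L)$. By \eqref{eq:logD}, $L\in\Lambda_0+o(L)$, so $L$ is good. This is again a contradiction.

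So all these germs are good. It follows that $\log m\in\Lambda_0+O(1)$: from \eqref{eq:logD} and \eqref{eq:balance} if $\lambda=0$, and from $m\asymp L_0'$ otherwise. By \eqref{eq:logD}, $x_\alpha\in\Lambda_0$. So $\zeta^\perp q=(\log\theta-\xi^j)q$ has coordinates in $\Lambda_0$. The map $\eta\mapsto\eta q$ is injective on $\fp_j\cap\fp_{j+1}^\perp$, which proves the claim.
\end{proof}

Later replacements of $p$ are by elements of $R_{j+1}$, so they preserve the conclusions of the lemma. The dimension of $R_j$ decreases, so we reach a level $J$ at which $f_J(t,1)$ is integrable. From now on $p$ is the last of the points chosen.

\subsection{The Hessian}
Fix $j\le J$. For $\eta\in\fr$ write $\eta=\eta_1+\dots+\eta_{j-1}+\eta^\parallel$, with $\eta_i\in\fr_i\cap\fr_{i+1}^\perp$ and $\eta^\parallel\in\fr_j$. Define seminorms
\[
\|\eta\|_j^2=\sum_{i<j}m_i|\eta_i|^2,\qquad[\eta]_j^2=\sum_{i<j}m_i|\eta_iq_i|^2.
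\]
They differ only because of the nilpotent stabilizers $\fu_i$. The group $R_j$ preserves the decomposition of $\eta$ and fixes $q_i$ for $i<j$. So conjugation by a bounded element of $R_j$ changes both seminorms by bounded factors. Let $N_j$ be the span of $R_j(p-p^j)$.

\begin{lemma}\label{lem:hess}
Let $x=w_j+n$, with $n\in e^{\xi^j}N_j$ and $D^j(n)=o(m_{j-1})$. Then for $\eta\in\fr$,
\begin{align*}
H_x(\eta-\eta^\parallel)&\lesssim[\eta]_j^2+o(\|\eta\|_j^2),\\
[\eta]_j^2+H_x(\eta^\parallel)&\lesssim H_x(\eta)+o(\|\eta\|_j^2).
\end{align*}
The implied constants are independent of $n$.
\end{lemma}
\begin{proof}
For $i<j$ let $n_i=x-w_i$, and normalize it with the thresholds of level $i$. It has no $R_i$-fixed component. By Lemma \ref{lem:level}(4) and (5), $\hat n_i\in q_i+S_i$.

We show that $\hat n_i\to q_i$, by downward induction on $i$. We have $D^{i+1}(x-w_{i+1})=o(m_i)$, by hypothesis if $i+1=j$, and by induction otherwise. Lemma \ref{lem:size}(2), applied to $w_{i+1}=w_i+(w_{i+1}-w_i)$, shows that the level $i$ normalization of $x-w_{i+1}$ tends to zero. That of $w_{i+1}-w_i$ tends to $q_i$, by Lemma \ref{lem:level}(4).

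Split $\eta_i$ into its component in $\fu_i$ and an orthogonal component, whose norm is comparable to $|\eta_iq_i|$. Lemma \ref{lem:force}(1) gives
\[
H_x(\eta_i)\lesssim m_i|\eta_iq_i|^2+o(m_i)|\eta_i|^2.
\]
This proves the first inequality. Next let $\zeta=\eta-\sum_{l<i}\eta_l\in\fr_i$. Then $\zeta-\eta_i\in\fr_{i+1}$ maps $\hat n_i$ into $S_i$, which is orthogonal to $\eta_iq_i$. So $|\zeta\hat n_i|\ge|\eta_iq_i|-o(|\eta_i|)$. Lemma \ref{lem:force}(1) now gives
\[
m_i|\eta_iq_i|^2\lesssim H_x(\zeta)+o(m_i)|\eta_i|^2\lesssim H_x(\eta)+\sum_{l<i}H_x(\eta_l)+o(m_i)|\eta_i|^2.
\]
Induction on $i$ bounds $[\eta]_j^2$. The bound on $H_x(\eta^\parallel)$ then follows from the first inequality.
\end{proof}

\subsection{Approximate solutions}
\begin{lemma}\label{lem:approx}
For each $j\le J$ there is a convergent definable curve $b_j(t)$ in $R$, which is a product of elements of $\exp\fp_j'$, such that:
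\begin{enumerate}
\item the curve $\gamma_j=b_je^{\xi^j}$ has integrable error for the point $p^j$;
\item $\|\tilde\eta\|_j\lesssim[\tilde\eta]_j$ for all $\tilde\eta=b_j^{-1}\eta b_j$ with $\eta$ Hermitian.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $b_1=1$. Assume the lemma for $j$, and write $b,m,\lambda,q$ for $b_j,m_j,\lambda_j,q_j$. Recall that $b$ commutes with $R_j$. Put
\[
\gamma=be^{\xi^{j+1}},\qquad x^0=\gamma p^j=bw_j,\qquad x=\gamma p^{j+1}=b(w_j+n).
\]
Then $n\in e^{\xi^j}N_j$ and $\hat n\to q$. The error of $\gamma_j$ is definable and integrable, hence $o(m)$. So
\begin{equation}\label{eq:velocity}
\Herm(\gamma'\gamma^{-1})=-\mu(x^0)+m\lambda+o(m).
\end{equation}
For a Hermitian unit vector $\eta$, consider the increasing function
\[
F(s)=\lan\mu(e^{s\eta}x)-\mu(x^0),\eta\ran,\qquad F'(s)=H_{e^{s\eta}x}(\eta).
\]

\step1{A lower bound for $F$.}
Put $\tilde\eta=b^{-1}\eta b$. By (2), Lemma \ref{lem:hess} and \eqref{eq:qsc},
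\begin{equation}\label{eq:coercive}
H_{w_j}(\tilde\eta)\lesssim\|\tilde\eta\|_j^2\lesssim F'(0).
\end{equation}
So Lemma \ref{lem:force}(2) gives $|F(0)|\lesssim m+(mF'(0))^{1/2}$. By \eqref{eq:qsc}, $F'(s)\asymp F'(0)$ for $s\le1$. Hence, for all $s>0$,
\begin{equation}\label{eq:lower}
F(s)\ge\eps\min(s,1)F'(0)-\frac{Cm}{\min(s,1)}.
\end{equation}
So far we have used only that $n\in e^{\xi^j}N_j$ and $D^j(n)\lesssim m=o(m_{j-1})$.

\step2{There is $\rho>0$ such that $F(\rho)+m\lan\lambda,\eta\ran\ge m/\rho$ for all large $t$ and all unit $\eta\in\fp'_{j+1}$.}
Otherwise there is a sequence of times $t\to\infty$ and of unit vectors $\eta$ along which
\[
F(s)\le-m\lan\lambda,\eta\ran+o(m)\qquad\text{for every fixed }s.
\]
By \eqref{eq:lower} and \eqref{eq:coercive}, the quantities $F'(0)$, $F(0)$ and $\|\tilde\eta\|_j^2$ are $O(m)$. Since $m=o(m_{j-1})$, after passing to a subsequence $\eta$ and $\tilde\eta$ converge to the same unit vector $\zeta\in\fp_j\cap\fp_{j+1}^\perp$. By \eqref{eq:qsc}, $\log F'$ is uniformly Lipschitz. So we may assume that $F/m$ converges in $C^1_{\rm loc}$ to an increasing function $F_\infty\le-\lan\lambda,\zeta\ran$, and $F_\infty'(s)\to0$ as $s\to\infty$.

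Fix $s$. Put $n_s=e^{s\zeta}n$ and $g=e^{s\eta}be^{-s\zeta}$. Then
\[
e^{s\eta}x=g(w_j+n_s),\qquad e^{s\eta}x^0=gw_j,\qquad g-b\to0.
\]
The element $\eta_s:=g^{-1}\eta g=e^{s\zeta}\tilde\eta e^{-s\zeta}$ tends to $\zeta$, and $\|\eta_s\|_j^2=O(m)$. Apply Lemma \ref{lem:hess} at $w_j+n_s$ and at $w_j$. Since $H_{w_j+n_s}(\eta_s^\parallel-\zeta)=o(m)$, we get
\begin{equation}\label{eq:flat}
H_{w_j}(\eta_s)+H_{w_j+n_s}(\zeta)\le CmF_\infty'(s)+o(m),
\end{equation}
with $C$ independent of $s$.

Suppose $e^{s\zeta}q$ is unbounded as $s\to\infty$. Separating the kernel of $\zeta$ gives $D^j(n_s)\lesssim D^j(\zeta n_s)+m$. So for large $s$ we have $D^j(\zeta n_s)\asymp D^j(n_s)\ge m$, with constants independent of $s$. Apply Lemma \ref{lem:force}(1) with $D^j(n_s)$ in place of $m$. It gives $H_{w_j+n_s}(\zeta)\gtrsim m$, contradicting \eqref{eq:flat}.

So $e^{s\zeta}q$ is bounded, and $\zeta e^{s\zeta}q\to0$ as $s\to\infty$. By \eqref{eq:moment}, $\lan\mu(e^{s\eta}x^0)-\mu(x^0),\eta\ran\ge0$. Hence
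\[
F(s)\ge-|\lan\mu(g(w_j+n_s))-\mu(gw_j),\eta\ran|.
\]
Estimate the right side by Lemma \ref{lem:force}(2), using \eqref{eq:flat} and $\zeta w_j=0$. Divide by $m$, let $t\to\infty$, and then let $s\to\infty$. We get $\lim F_\infty\ge0$, so $\lan\lambda,\zeta\ran\le0$. But $q$ has only non-positive weights for $\zeta$, and $\zeta q\ne0$. So $\lan\lambda,\zeta\ran=-\lan\zeta q,q\ran>0$, a contradiction.

\step3{Construction of $b_{j+1}$.}
For $y\in\fp'_{j+1}$ put
\[
Y(t,y)=\mu(e^yx)+\Herm(e^y\gamma'\gamma^{-1}e^{-y}).
\]
This lies in $\fp'_{j+1}$, because $e^yx$ is fixed by $R_{j+1}$ and $\gamma'\gamma^{-1}\in\fr'_{j+1}$. By \eqref{eq:velocity},
\[
\lan Y(t,s\eta),\eta\ran=F(s)+m\lan\lambda,\eta\ran+o(m).
\]
By Step 2 this is positive for $s=\rho$. By Brouwer's theorem, $Y(t,\cdot)$ has a zero $y(t)$ with $|y|<\rho$, and we choose it definably. Put $b_{j+1}=e^yb$. The error of $\gamma_{j+1}=e^y\gamma$ is $O(|y'|)$. This is integrable, because a bounded definable curve has finite length. So (1) holds.

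If $y\ne0$, take $\eta=y/|y|$. Then $F(|y|)=O(m)$, so \eqref{eq:lower} and \eqref{eq:coercive} give
\begin{equation}\label{eq:small}
\|\tilde y\|_j^2\lesssim m,\qquad\tilde y:=b^{-1}yb.
\end{equation}

\step4{Proof of {\rm(2)} for $j+1$.}
Suppose it fails. Then along a sequence of times there are Hermitian $\eta$ such that $\vartheta=b_{j+1}^{-1}\eta b_{j+1}$ satisfies $\|\vartheta\|_{j+1}=1$ and $[\vartheta]_{j+1}\to0$. We may assume $\eta\perp\fp_{j+1}$, so that $|\vartheta|^2\lesssim1/m$. Any limit point of $m^{1/2}\vartheta$ lies in $\fr_j\cap\fr_{j+1}^\perp$ and annihilates $q$. So it lies in $\fu_j$ and is nilpotent. It is also conjugate to a Hermitian element, so it is zero. Thus $|\vartheta|=o(m^{-1/2})$ and $\|\vartheta\|_j\to1$.

We have $b^{-1}\eta b=e^{\tilde y}\vartheta e^{-\tilde y}$. Since the $\fr_i$ are subalgebras, the Lie bracket satisfies
\[
\|[\eta',\eta'']\|_j\lesssim\|\eta'\|_j|\eta''|+|\eta'|\,\|\eta''\|_j.
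\]
By \eqref{eq:small}, $\tilde y-\tilde y^\parallel\to0$. Expanding the exponentials, we get
\[
\big\|e^{\tilde y}\vartheta e^{-\tilde y}-e^{\tilde y^\parallel}\vartheta e^{-\tilde y^\parallel}\big\|_j\lesssim\|\tilde y\|_j|\vartheta|+|\tilde y-\tilde y^\parallel|\,\|\vartheta\|_j\to0.
\]
As $\tilde y^\parallel\in\fr_j$ is bounded, it follows that $[b^{-1}\eta b]_j\to0$ while $\|b^{-1}\eta b\|_j\gtrsim1$. This contradicts (2) for $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
We have replaced the given point by a translate, which we call $r_*p$. So it suffices to treat the final point $p$, with $r_*=1$. The case $p=0$ is trivial, so assume $J>1$.

Let $r(t)$ be a solution and let $a\in R_J$. The curve $a\gamma_J$ has the same error for $p^J$ as $\gamma_J$. Write $r=ke^{s\eta}a\gamma_J$, with $k\in K_R$, $s\ge0$ and $\eta$ a Hermitian unit vector. Define $F$ as in Lemma \ref{lem:approx}, with $x=a\gamma_Jp$ and $x^0=a\gamma_Jp^J$. Here $x=b_J(w_J+n)$ with $n\in e^{\xi^J}N_J$. The function $m:=f_J(t,1)\asymp D^J(n)$ is integrable, and hence is $o(m_{J-1})$. So \eqref{eq:coercive} and \eqref{eq:lower} hold. Up to an integrable term, $s'=-F(s)$. Therefore
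\[
(s^2)'\le-\eps\,s\min(s,1)\,m_{J-1}|\eta-\eta^\parallel|^2+(1+s)\,\delta(t)
\]
with $\delta$ integrable. It follows that $s(t)$ is bounded and converges. Since $m_{J-1}$ is not integrable, we also get $\liminf s|\eta-\eta^\parallel|=0$.

Take $a=1$. Along a sequence of times, $s\eta$ converges to some $y\in\fp_J$. Now take $a=e^y$. The new distance $s(t)$ tends to zero along that sequence. Since it converges, it tends to zero. So $r(t)e^{-\xi^J(t)}$ converges in $K_R\backslash R$ to $a\lim b_J$. As $\xi^J=\sum_{k\ge1}\ell_k\xi_k$ with commuting $\xi_k$, this proves the first assertion.

For the second, gradient lines of a convex function satisfy
\[
\Psi(r(t)p)\le\Psi(yp)+\frac{\dist(r(t_0),y)^2}{2(t-t_0)}\qquad\text{for all }y\in R.
\]
Choose $\eta$ with $e^{s\eta}p\to0$. Then $\Psi(e^{s\eta}p)$ decays exponentially in $s$, by Lemma \ref{lem:size}. Take $y=e^{s\eta}$, with $s$ a large multiple of $\log t$.
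\end{proof}

\appendix
\section{Some results on definable functions}

In Section \ref{sec:model}, {\em definable} refers to an o-minimal expansion of the structure $\R_{\rm an,exp}$ of \cite{DMM}. We use the following facts.
\begin{enumerate}
\item Sums of products of globally subanalytic functions and their logarithms form a class that is stable under integration with parameters \cite{CM}. Hence $\Psi$ and the functions $D_w$ are definable in $\R_{\rm an,exp}$.
\item If $F$ is definable in an o-minimal structure and $\rho'=F(t,\rho)$ on an interval, then adjoining $\rho$ preserves o-minimality \cite{Sp}, \cite[Proposition 7]{MS}. This includes antiderivatives. We enlarge the structure in this way finitely many times.
\item Every definable family of non-empty sets has a definable selection. Every definable function of $t$ is eventually $C^1$ and monotone \cite{vdD}. So bounded definable curves converge and have finite length near infinity. Ratios of definable functions have limits in $[-\infty,\infty]$, and l'H\^opital's rule applies in both directions to unbounded denominators. In particular, a definable integrable function is $o(m)$ for every positive definable $m$ that is not integrable.
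\end{enumerate}

\end{document}
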